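# Universality for quantum Ising ladders

Claude

*Autonomous unpublished manuscript*

### Double covers and the spectrum at the critical point

## Summary

Magnets that differ microscopically are expected to look alike at a continuous phase transition. For the transverse field Ising model on $\mathbb Z\times W$, with $W$ a finite connected graph, this means that the critical behaviour should be that of the exactly solvable chain. We prove this for the energy spectrum, for every $W$ and without a small parameter.

At the critical point, the rescaled levels of a long ring converge, with multiplicities, to the scaling dimensions of the Ising conformal field theory. The dynamical exponent is $1$ and the central charge is $\frac12$. On the disordered side, the scaling limit of the even spectrum is that of a free relativistic fermion. The main tool is a switching lemma which compares a space–time torus with its double covers.

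# 1. Introduction and background

A critical quantum magnet on a ring of length $L$ should have low-lying energy levels spaced by about $1/L$. Conformal field theory predicts much more. After one normalization, the levels should be the scaling dimensions of the theory [7], and the correction to the ground state energy should give its central charge [1, 5]. These predictions are the usual means of recognizing a universality class numerically. They are hard to prove for a model which cannot be diagonalized.

## 1.1. Quantum ladders

Let $W$ be a finite connected graph. On the Cartesian product $(\mathbb Z/L\mathbb Z)\times W$, consider
$$H_L=-\lambda\sum_{\text{edges }yz}\sigma^{(3)}_y\sigma^{(3)}_z-\sum_y\sigma^{(1)}_y .$$
Let $\lambda_c\in(0,\infty)$ be the value at which the ground state susceptibility of the infinite system diverges. This is the threshold $\rho_{\rm s}/2$ of Björnberg's thesis [3]. For $\mathbb Z^d$, Björnberg and Grimmett showed that it is also the threshold for magnetization [3, Chapter 3].

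If $W$ is a point, the model is solvable by free fermions [21]. The ladder, in contrast, has no nontrivial local conserved quantities [8], although numerical work supports the same critical behaviour [24]. The thesis [3] develops graphical representations and uses them to locate the critical point on some one-dimensional graphs where exact methods fail. We use the same representations to find the critical spectrum.

Earlier universality results mostly concern small perturbations of the classical planar model. Giuliani and Mastropietro [13] obtained central charge $\frac12$ for weak ferromagnetic perturbations. Energy correlations were treated in [12], and spin correlations in the recent preprint [20]. Without a small parameter, Aizenman, Duminil-Copin, Tassion and Warzel [2] proved that critical boundary correlations of classical finite-range ferromagnets are asymptotically Pfaffian. That work is the closest to ours in method, but it does not identify exponents. Arguments which deduce rotational invariance from reflection positivity [22] need diagonal reflections, and a ladder has no symmetry exchanging space and time.

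## 1.2. Statement of the main results

Write $E_0(L)<E_1(L)\le\cdots$ for the eigenvalues of $H_L$. A state is *even* or *odd* according to its sign under the global spin flip.

**Theorem 1.1.** *Let $\lambda=\lambda_c$, and define the velocity $\nu_L=4L(E_1-E_0)/\pi$. The following hold as $L\to\infty$.*

*(i) For every $q\in(0,1)$,*
$$\sum_k q^{L(E_k-E_0)/2\pi\nu_L}\to\frac12\sum_\pm\prod_{n\ge1}(1\pm q^{n-1/2})^2+q^{1/8}\prod_{n\ge1}(1+q^n)^2 .$$
*The last term is the contribution of the odd states.*

*(ii) $\nu_{L'}/\nu_L\to1$ uniformly for $L\le L'\le2L$. In particular, $E_1-E_0=L^{-1+o(1)}$.*

*(iii) With $e_\infty=\lim E_0(L)/L$,*
$$E_0(L)=Le_\infty-(c+o(1))\frac{\pi\nu_L}{6L},\qquad c=\frac12 .$$

Thus the ratios $(E_k-E_0)/(E_1-E_0)$ converge to $0,1,8,9,9,16,16,16,16,\dots$, whatever the cross-section $W$.

**Theorem 1.2.** *There are functions $\xi(\lambda)\to\infty$ and $m(\lambda)\to0$ with the following property. If $\lambda\uparrow\lambda_c$ and $L/\xi\to\ell\in(0,\infty)$, then for every $t>0$,*
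$$\operatorname{tr}_{\rm even}e^{-t(H_L-E_0)/m}\to\frac12\sum_\pm\ \prod_{p\in\frac{2\pi}\ell(\mathbb Z+\frac12)}\Big(1\pm e^{-t\sqrt{1+p^2}}\Big).$$

## 1.3. Outline

For a planar Ising model, the partition function of a torus is a combination of four Pfaffians, and these multiply under double covers; see [9, 15] for such covering formulae. In Chapter 2 we express the failure of these identities for a ladder through probabilities of avoided crossings. In Chapter 3 we show that these probabilities vanish near $\lambda_c$.

Chapter 4 finds the time scale that goes with a given length. In Chapter 5 we solve the limiting identities on the disordered side of $\lambda_c$. They define a positive measure on towers of covers, and this measure is determined by a Radon transform. Chapter 6 passes to $\lambda_c$ by monotonicity.

The letters $K$ and $\kappa$ denote large and small positive constants, which may change from line to line.

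# 2. Space–time tori and their double covers

> *Summary.* We recall the graphical representations, prove a switching lemma for double covers, and study long thin tori.

## 2.1. Definitions and basic facts

Space–time is $\mathbb X=\mathbb Z\times W\times\mathbb R$. We project it to the plane by forgetting $W$, with time vertical. A lattice $\Lambda\subset\mathbb Z\times\mathbb R$ defines a torus $\mathbb X/\Lambda$ of area $|\Lambda|$. Its *systole* is the length of a shortest nonzero vector. A *character* is one of the three nonzero homomorphisms $\Lambda\to\mathbb Z/2$.

**Colourings.** A sourceless colouring $\psi$ of [3, §3.2] is a disjoint union of loops, made of bridges and vertical ('odd') intervals. Its weight, relative to Lebesgue measure on the positions of the bridges, is
$$\lambda^{\#\text{bridges}}\,e^{-2(\text{odd length})}.$$
Let $Z=Z(\Lambda)$ be the total weight. Each colouring has a homology class in $\Lambda/2\Lambda$. For a character $\alpha$, put $a_\alpha=E(-1)^{\alpha(\psi)}$.

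Let $\omega$ follow the $q=2$ random-cluster measure $\phi$, with bridge rate $2\lambda$ and death rate $1$. By Euler's formula, a uniform element of the mod 2 cycle space of $\omega$ has the law of $\psi$; compare [14]. Hence
$$a_\alpha=\phi(\alpha\text{ vanishes on every cycle}).$$
By the stochastic inequalities of [3, §2.2], $a_\alpha$ decreases in $\lambda$, and it increases if part of the torus is removed. The decrease is strict, by analyticity. The FKG inequality gives
$$a_{\alpha+\beta}\ge a_\alpha a_\beta.\tag{2.1}$$
If loops are explored one at a time, the unexplored part is a colouring of a smaller region. Therefore
$$P(\psi\text{ has at least }k\text{ loops that are }\alpha\text{-odd})\le(1-a_\alpha)^k.\tag{2.2}$$

**Sectors.** Given a basis $(u,v)$ of $\Lambda$, let $\gamma,\alpha$ be the dual characters, so that $\gamma(u)=\alpha(v)=1$ and $\gamma(v)=\alpha(u)=0$. Define $A,B,C,D$ by
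$$Z=A+B,\quad Za_\gamma=A-B,\quad Za_\alpha=D+C,\quad Za_{\alpha+\gamma}=D-C.$$
The classes $0,v,u,u+v$ have weights $\frac12(A+D)$, $\frac12(A-D)$, $\frac12(B+C)$, $\frac12(B-C)$. Together with (2.1), this gives
$$|C|\le B,D\le A,\qquad A|C|\le BD,\qquad B^2+D^2\le A^2+C^2.\tag{2.3}$$
For $g\in\Lambda/2\Lambda$, let $P_g$ be $Z$ minus twice the weight of the class $g$:
$$P_0=B-D,\quad P_v=B+D,\quad P_u=A-C,\quad P_{u+v}=A+C.$$
Note that $2P_0/Z=1-\sum_\beta a_\beta$.

**Transfer operators.** Call the basis *axial* if $v$ lies on a coordinate axis. In that case write $\ell=|v|$, and let $r$ be the distance from $u$ to that axis.

If $v$ is horizontal, the transfer operator is $e^{-H_\ell}$, up to a constant, with periodic or antiperiodic spins. If $v$ is vertical, it acts on functions of the periodic or antiperiodic trajectories of one column, with kernel $\exp(\lambda\int\sum_w\sigma_w\sigma'_w\,dt)$. This kernel is positive semidefinite and of trace class.

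In both cases $A,B$ are the traces over the even and odd periodic states, and $D,C$ are those over the even and odd antiperiodic states. Each has the form
$$\sum_ke^{i\theta_k}e^{-rE_k}.\tag{2.4}$$
The levels $E_k$ depend only on $v$. The phases depend on the component of $u$ along $v$, the *twist*, and vanish when it does. The lowest level is simple and belongs to $A$.

The *rectangle* $(L,T)$ is the lattice generated by $(L,0)$ and $(0,T)$. We denote its horizontal, vertical and diagonal classes by $x,t,d$. We write $a_x$ and $a_t$ for the characters which count horizontal and vertical winding.

**The critical point.** We need two standard consequences of the Simon–Lieb inequality [3, §§3.3, 3.5]. Let $\langle\cdot\rangle$ be the free infinite-volume state. At $\lambda_c$, the integral of the two-point function over each unit shell, summed over the layers, is bounded below. So
$$\sum_{w\in W}\int_{|y|\le n}\langle\sigma_{(0,w,0)}\sigma_y\rangle\,dy\ge\kappa n.\tag{2.5}$$
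For fixed $\lambda<\lambda_c$, correlations decay exponentially, uniformly on large rectangles. So for $L,T\ge K$,
$$1-a_t\le KLTe^{-\kappa T},\qquad1-a_x\le KLTe^{-\kappa L}.\tag{2.6}$$

**Cells.** Take an independent Poisson process of *cuts*, of rate $4$. Let $\hat\psi$ consist of the bridges of $\psi$ and all vertical lines, broken at those cuts which do not lie on $\psi$. A *cell* is a set $I\times W\times J$, with $I,J$ bounded intervals. It is *full* if it contains no cut and has a bridge on every edge of $I\times W$. A full cell is connected in $\hat\psi$. A *unit* cell has one column and height $1$.

**Lemma 2.1.** *Let $\lambda_c/2\le\lambda\le\lambda_c$. Given the configuration outside some disjoint cells, their contents are independent. Each is full with probability at least $\varpi>0$, where $\varpi$ depends only on its size.*

*Proof.* Independence holds because the weight is local. The outside configuration fixes only the parity of the number of internal bridges ending on each line of the cell. The exponential factor in the weight is bounded above and below. Adding two bridges to an edge respects the parities, and the bound follows. ∎

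## 2.2. The covering lemma

Fix a basis $(u,v)$, and let $\Lambda'=\ker\gamma$, with basis $(2u,v)$ and dual characters $\gamma',\alpha$. Primes will refer to $\Lambda'$.

Let $\psi_1,\psi_2$ be independent colourings for $\Lambda$, and let $\zeta=\psi_1+\psi_2$ mod 2. Let $\mathcal G$ consist of the bridges of both, and all vertical lines, broken at those cuts which lie on neither. Let $N$ be the number of components of $\mathcal G$ on which $\zeta$ is $\gamma$-odd. Let $\mathcal T$ be the event that $\gamma$ vanishes on all cycles of $\mathcal G$. On $\mathcal T$ the graph $\mathcal G$ lifts to the cover, so its cycles have classes in $\Lambda'/2\Lambda'$. Put
$$\mathcal E_1=P(\zeta\text{ has class }v,\ N>0),\qquad\mathcal E_2=P(\mathcal T,\ \zeta\text{ has class }2u\text{ in }\Lambda'/2\Lambda').$$

**Lemma 2.2 (Covering lemma).** *We have $P(\mathcal T)=a_\gamma$, and for $\beta\in\{\gamma',\gamma'+\alpha\}$,*
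$$\frac{Z'}{Z^2}=P(N=0),\qquad\frac{Z'a'_\alpha}{Z^2}=E[(-1)^{\alpha(\zeta)};N=0],\qquad\frac{Z'a'_\beta}{Z^2}=E[(-1)^{\beta(\zeta)};\mathcal T].\tag{2.7}$$
*In particular $a_\gamma Z^2\le Z'\le Z^2$. Put $\Delta_A=A^2-A'$ and $\Delta_B=B^2-B'$. Then $|\Delta_B|\le\Delta_A$, and*
$$C'=C^2-\Delta_A+(\mathcal E_1+2\mathcal E_2)Z^2,\qquad D'=D^2-\Delta_B+(\mathcal E_1-2\mathcal E_2)Z^2.\tag{2.8}$$

The inequality $Z'\le Z^2$ is a case of Ruozzi's theorem [23].

*Proof.* Up to a constant, a pair of colourings with its effective cuts has weight
$$\lambda^{\#\text{bridges}}\,4^{\#\text{cuts}}\,e^{2(\text{odd length of }\zeta)}.$$
This depends only on $(\mathcal G,\zeta)$. So, given these, $\psi_1$ is uniform on the cycle space of $\mathcal G$. This is the switching lemma of [3, §3.3], and it gives $P(\mathcal T)=a_\gamma$.

Now take a colouring of the cover, let $\zeta$ be its projection, and keep the cuts at points neither of whose lifts is odd. The same weight results. A given $\zeta$ has a lift if and only if $N=0$: trace $\zeta$ through each component, using each edge outside $\zeta$ on both sheets or on neither. Two lifts differ by the full preimage of a cycle of $\mathcal G$. So there are as many lifts as there are choices of $\psi_1$.

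Every lift has $\alpha$-parity $\alpha(\zeta)$. Adding the preimage of a cycle changes the $\beta$-parity by the $\gamma$-parity of that cycle. The $\beta$-parity is therefore uniform off $\mathcal T$, and equals $\beta(\zeta)$ on $\mathcal T$. This proves (2.7).

It follows that
$$\Delta_A+\Delta_B=Z^2P(\gamma(\zeta)=0,\ N>0)\ge0,\qquad\Delta_A-\Delta_B=Z^2a_\gamma-Z'a'_{\gamma'}\ge0.$$
Independence and switching give
$$2Z^2P(\zeta\text{ has class }v)=A^2+B^2-C^2-D^2,\qquad2P(\mathcal T,\alpha(\zeta)=0)=a_\gamma+a_\alpha a_{\alpha+\gamma}.$$
Inserting these in (2.7), we obtain
$$D'+C'=Z'-(A^2+B^2-C^2-D^2)+2\mathcal E_1Z^2,$$
$$A'-B'+D'-C'=A^2-B^2+D^2-C^2-4\mathcal E_2Z^2.$$
These are equivalent to (2.8). ∎

A *crossing* of a colouring is a point of $\mathbb Z\times\mathbb R$ which lies in the projections of two distinct lifts to $\mathbb X$ of non-contractible loops. Almost surely, two such lifts whose projections meet have a crossing. Let $\mathcal H$ be the set of colourings whose loops all have integer classes in $\Lambda'$, with sum congruent to $2u$ modulo $2\Lambda'$.

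**Lemma 2.3.** *We have $\mathcal E_2\le4P(\psi_1\in\mathcal H,\mathcal T)$. In each colouring of $\mathcal H$ one can choose at most two crossings so that joining the two strands at each creates a $\gamma$-odd cycle.*

*Proof.* The first claim holds because the class of $\psi_1$ is uniform on a subgroup containing the class of $\zeta$.

Suppose that two loops have non-parallel classes, and take lifts $\ell_1,\ell_2$. Then $\ell_1$ crosses both $\ell_2$ and $\ell_2+u$, and these two crossings suffice.

Otherwise all classes are multiples of one primitive vector $g$. If $g$ were in $\Lambda'$, we would have $g\equiv2u$ modulo $2\Lambda'$, contradicting primitivity. So $\gamma(g)=1$. A lift of a non-contractible loop and its translate by $g$ are periodic curves which reach the same extreme levels transverse to $g$. They therefore cross, and this crossing suffices. ∎

## 2.3. Thin tori

Cutting a torus along a curve changes $\log Z$ by at most a constant times the length of the curve. So $\log Z/|\Lambda|$ converges as the systole diverges. *From now on we normalize all weights so that this limit is $0$.* For a fixed vector $w$, the limit
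$$f(w)=\lim_{|\Lambda|\to\infty}\frac{\log Z(\Lambda)}{|\Lambda|},\qquad\Lambda=\langle w,u\rangle,$$
exists for the same reason. Since $Z'\le Z^2$,
$$0\le f(2w)\le f(w),\qquad\log Z(\Lambda)\ge|\Lambda|f(w)\quad\text{for primitive }w\in\Lambda.\tag{2.9}$$

Let $b=1-a_\gamma$, where $\gamma(w)=0$. The limit $\tau(w)=-\lim|\Lambda|^{-1}\log b$ also exists. Indeed, a fixed band around the cylinder $\mathbb X/\mathbb Zw$ is connected in $\omega$ with conditional probability bounded below. By FKG, $b$ is then comparable to the probability that a piece of this cylinder with wired ends is crossed. That probability is multiplicative in the length, up to constants.

Fix a small $\epsilon_1>0$. Call $\Lambda$ *thin* if its systole is at least $10$, one character $\gamma$ has $b=1-a_\gamma\le\epsilon_1$, and the other two have $a\le\epsilon_1$. By (2.3), each $\gamma$-odd class then has probability at least $b/8$.

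**Lemma 2.4.** *Let $\lambda_c/2\le\lambda\le\lambda_c$, and let $\epsilon_1$ be small enough. If $\Lambda$ is thin, then so is $\Lambda'=\ker\gamma$, with distinguished character $\gamma'$ or $\gamma'+\alpha$. Moreover $\kappa b^2\le b'\le Kb^2$.*

*Proof.* We have $P(\mathcal T^c,\gamma(\zeta)=0)=\frac12(1+a_\gamma^2)-a_\gamma=b^2/2$. Given $\psi_1\in\mathcal H$, with probability at least $\varpi^2-b$ we have $\gamma(\psi_2)=0$ and the crossings of Lemma 2.3 lie in full unit cells of $\psi_2$. Hence $\mathcal E_2\le Kb^2$. By (2.7), the class $2u$ has probability at most $Kb^2$ on the cover, so
$$a'_{\gamma'}+a'_{\gamma'+\alpha}\ge1-Kb^2.$$
By (2.1) and (2.7),
$$a'_{\gamma'}a'_{\gamma'+\alpha}\le a'_\alpha\le\frac{a_\alpha^2+a_{\alpha+\gamma}^2+b^2}{2a_\gamma}\le2\epsilon_1^2.$$
So one of the two factors is $O(\epsilon_1^2)$ and the other is $1-O(\epsilon_1^2)$. Thus $\Lambda'$ is thin. The class $2u$ is odd for its distinguished character, so $b'\le Kb^2$.

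For the lower bound, (2.7) gives $b'\ge P(\mathcal T^c,N=0)$. With probability at least $b^2/64$, the classes of $\psi_1,\psi_2$ are $u,u+v$. If $N=0$ on half of this event, we are done.

Otherwise, with probability at least $\kappa b^2$, the graph $\mathcal G$ has two components with $\gamma$-odd cycles, and its cycles span $\Lambda/2\Lambda$. Resample $\psi_1$. We find that, with probability at least $\kappa b^2$, it has two $\gamma$-odd loops and also has loops in two distinct nonzero classes. By (2.2) we may require exactly two $\gamma$-odd loops, at a cost of $b^3$. Either these two loops cross, or a third loop crosses both. With probability at least $\varpi^2-b$, the colouring $\psi_2$ has no $\gamma$-odd loop and is full at these crossings. Then $\mathcal T$ fails and $N=0$. ∎

A *tower* is a sequence $\Lambda_0\supset\Lambda_1\supset\cdots$ of lattices, each of index two in the previous one, with $\Lambda_{j+1}\ne2\Lambda_{j-1}$. The quotients $\Lambda_0/\Lambda_j$ are cyclic. So the intersection is either $\mathbb Zw$ with $w$ primitive, and the tower *ends at $w$*, or it is trivial, and the tower is *irrational*. Iterating Lemma 2.4 produces a tower along which $Z'\ge Z^2/2$. This gives the following.

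**Corollary 2.5.** *Let $\Lambda$ be thin. If its tower is irrational, then $Z\le2$. If its tower ends at $w$, then*
$$\log Z\le\log2+|\Lambda|f(w),\qquad b\asymp e^{-|\Lambda|\tau(w)},$$
*with constants depending only on $W$.*

# 3. Emergent planarity

> *Summary.* Near the critical point, long paths which cross in projection are almost always connected. Hence the error terms in the covering lemma vanish.

## 3.1. Circuits at the critical point

A *circuit* about $z\in(\mathbb Z+\frac12)\times\mathbb R$ is a cycle whose projection winds an odd number of times about $z$.

**Proposition 3.1.** *At $\lambda_c$, the free infinite-volume random-cluster configuration almost surely has circuits about $z$ outside every bounded set.*

*Proof.* Let $\theta$ be the probability that there is no circuit about $z$. By finite energy it suffices to show that $\theta=0$. Suppose that $\theta>0$.

*Step 1: opposite quadrants decorrelate.* In a free box, let $\mu_z^\downarrow$ be the function of the spins which reverses all couplings across the vertical ray below $z$. Define $\mu_z^\uparrow$ with the ray above $z$. These are the disorder variables of Kadanoff and Ceva; see [17] for constraints on them in gapped chains. Their correlations with spins are random-cluster expectations, and so converge as the box grows, whatever its centre.

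The limit of $\langle\prod_{z\in S}\mu_z\rangle$ is the probability that every cycle has even total winding about $S$. This event holds if no point of $S$ has a circuit. It implies that no point of $S$ has a circuit of diameter less than the separation of $S$. The free measure is tail trivial [3, §2.3], so the probability tends to $\theta^{|S|}$ as the points separate.

The model is reflection positive in horizontal lines, and in vertical lines between columns. Two perpendicular mirrors give
$$|\langle F_1F_2F_3F_4\rangle|\le\prod_i\|F_i\|$$
for functions supported in the four quadrants, where $\|F\|^4$ is the mean product of the four images of $F$ [10]. By the previous paragraph, $\|\mu_z-\theta\|\le\delta(s)$ if $z$ is at distance $s$ from both mirrors, where $\delta(s)\to0$. If $M$ is the integral of the spins over a region, the inequalities of Hölder and Lebowitz [16] give $\|M\|^4\le3\langle M^2\rangle^2$.

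Let $M,M'$ be such integrals over regions to the north-east and south-west of $z$, at distance at least $s$ from the two lines through $z$. Apply the reflection bound to $(\mu^\downarrow_z-\theta)MM'$, with mirrors meeting at $z+(-s,s)$. Apply it also to $(\mu^\uparrow_z-\theta)MM'$, with mirrors meeting at $z+(s,-s)$. Flipping all spins to the right of $z$ shows that $\langle\mu^\downarrow_zMM'\rangle=-\langle\mu^\uparrow_zMM'\rangle$. Adding the two bounds, we get
$$\theta\langle MM'\rangle\le\sqrt3\,\delta(s)\langle M^2\rangle^{1/2}\langle M'^2\rangle^{1/2}.\tag{3.1}$$

*Step 2: slow growth.* Let $V(i,j)=2^{-i-j}\langle M^2\rangle$ for a block of width $2^i$ and height $2^j$. This is increasing in $i$ and $j$. The mixed difference
$$V(i+1,j+1)-V(i+1,j)-V(i,j+1)+V(i,j)$$
equals $2^{-i-j}\langle MM'\rangle$ for two such blocks which share a corner. Correlations are nonnegative, so a margin of fixed width carries a vanishing fraction of $\langle M^2\rangle$. Given $\epsilon>0$, (3.1) therefore bounds the mixed difference by $\epsilon V(i,j)$ for all $i,j\ge k(\epsilon)$. Summing and iterating,
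$$V(j,j)\le\big(V(j,k)+V(k,j)\big)\sum_n\epsilon^n\binom jn^2\le\big(V(j,k)+V(k,j)\big)(1+\sqrt\epsilon)^{2j}.\tag{3.2}$$

*Step 3: contradiction.* Let $M,M'$ be the spin totals over two horizontal or two vertical segments of length $2^j$, side by side at distance $s\ge1$. Then $\langle(M-M')^2\rangle\le K2^js^2$. For vertical segments this is Gaussian domination [11, 4]. For horizontal segments, the left side is concave in $s$ by the spectral theorem, and its slope at $0$ is at most $K2^j$.

Put $\bar V=2^{-j}\langle M^2\rangle$. Segments within distance $\kappa\bar V^{1/2}$ have covariance at least $\frac12\langle M^2\rangle$, so $V(j,j)\ge\kappa\bar V^{3/2}$. Hence $V(j,k)+V(k,j)\le K2^kV(j,j)^{2/3}$. Now (3.2) gives $V(j,j)\le K(\epsilon)(1+\sqrt\epsilon)^{6j}$. For small $\epsilon$ this contradicts (2.5). ∎

## 3.2. Joining two paths

In the rest of this chapter $\lambda_n\le\lambda_c$, $\lambda_n\to\lambda_c$, and the systole of $\Lambda_n$ diverges. The idea of joining two paths of one configuration through circuits of an independent one is taken from [2]. The local modifications are in the spirit of [19].

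**Proposition 3.2.** *Let $\Gamma_1^n,\Gamma_2^n$ be deterministic paths in $\mathbb X$ which start above the origin and have diverging diameters. With probability tending to $1$, the lift of $\hat\psi$ connects them.*

*Proof.* We first draw two consequences from Lemma 2.1.

(a) *Let $S$ be a fixed set, and take disjoint cells of one size, each meeting a fixed path $\Gamma$. The probability that the cluster of $S$ meets $k$ of these cells, but not $\Gamma$, is at most $(1-\varpi)^k$.* To see this, explore the cluster and reveal each cell on first entering it.

(b) *Cover $\Gamma_1$ by unit cells and condition on their exterior. In an annulus crossed by $\Gamma_1$, the probability of a circuit of $\hat\psi$ attached to $\Gamma_1$ is at least $\varpi$ times the probability of a circuit.* To see this, reveal the cells in a fixed order. Every circuit passes through one of them. If some content of the next cell would complete the first circuit, then a full cell would do so too, and would attach it to $\Gamma_1$.

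Disjoint annuli are conditionally independent in (b). Moreover, every circuit attached to $\Gamma_1$ meets a unit cell of $\Gamma_2$. So (a) and (b) give, for any deterministic family of disjoint annuli,
$$P(\psi\text{ has circuits in }k\text{ of the annuli, but }\Gamma_1\not\leftrightarrow\Gamma_2)\le\delta_k,\qquad\delta_k\to0.\tag{3.3}$$

The bridges and deaths of $\omega$ are dominated by Poisson processes. So we may pass to a subsequence along which the probabilities of all local events for $(\omega,\psi,\text{cuts})$ converge. The limit is translation invariant and satisfies Lemma 2.1, and its $\omega$ dominates the free measure at $\lambda_c$.

We claim that, in the limit, $\psi$ almost surely has either an infinite strand or infinitely many circuits about $(\frac12,0)$. Off this event, let $F=\pm1$ be the parity of the number of circuits. On it, let $F=0$. Adding to $\psi$ a circuit chosen from $\omega$ preserves the law and changes $F$ into $-F$. By Proposition 3.1 this circuit can be taken arbitrarily far away, so it does not affect a local approximation of $F$. Hence $F=0$ almost surely.

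The case of infinitely many circuits is covered by (3.3). For the other case, note that $\hat\psi$ has at most one infinite cluster. This is the Burton–Keane argument [6], as in [3, §2.3], with Lemma 2.1 supplying the modifications.

Given $\epsilon$, choose a cell size so that, if an infinite strand exists, one meets a given cell, except with probability $\epsilon$. Along each $\Gamma_i$ take $2k$ disjoint cells of this size, inside a fixed box. Except with probability $4\epsilon$, the existence of an infinite strand implies that half of the cells along each path meet one. By (a), with $k$ large, both paths are then attached within the box to the infinite cluster, except with probability $\epsilon$.

In this argument 'infinite' may be replaced by 'reaching a large fixed distance', with errors which do not depend on the paths. So it applies for all large $n$. ∎

## 3.3. The doubling identities

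From now on, limits in $n$ are taken along a free ultrafilter. It is arbitrary, so statements proved for all sequences give ordinary uniform statements. Call $(\lambda_n,\Lambda_n)$ *regular* if all three $a_\beta$ have positive limits.

**Theorem 3.3.** *For a regular sequence, $\mathcal E_1,\mathcal E_2\to0$. In particular, up to $o(Z^2)$,*
$$P_0'=P_0P_v,\qquad P'_{2u}=P_uP_{u+v}.\tag{3.4}$$
*Moreover $\Lambda'$ is regular, with lower bounds depending only on those for $\Lambda$.*

*Proof.* The graph $\mathcal G$ contains $\psi_1\cup\hat\psi_2$. So, by Proposition 3.2, the two strands at a crossing chosen from $\psi_1$ are joined with probability tending to $1$. Lemma 2.3 now gives $\mathcal E_2\to0$.

On the event defining $\mathcal E_1$, two distinct components carry distinct nonzero classes. With conditional probability at least $\frac1{16}$, $\psi_1$ has these classes on these components. It then contains two loops, with distinct nonzero classes, which are not joined. Such loops cross, and their number is tight by (2.2). Hence $\mathcal E_1\to0$, and (3.4) follows from (2.8).

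Finally, the two numbers $Z'a'_\beta/Z^2$ in (2.7) are at most $a_\gamma$, and their sum is $a_\gamma+a_\alpha a_{\alpha+\gamma}-o(1)$. So each is at least $a_\alpha a_{\alpha+\gamma}-o(1)$. The third character is covered by (2.1). ∎

# 4. Critical tori

> *Summary.* Two finite-size criteria show that, at the critical point, each length $L$ has a time scale $T(L)$ for which the torus is neither ordered nor disordered.

## 4.1. Finite-size criteria

Consider rectangles with an axial basis and fixed $v$. Let $\varrho(r)$ be the share of the lowest level in $Z$. It increases with $r$, and $\varrho\ge Z'/Z^2\ge a_\gamma$. By (2.4),
$$a_\alpha(r_2)\le a_\alpha(r_1)/\varrho(r_1)\qquad(r_2\ge r_1).\tag{4.1}$$
Also $C\ge0$, $B'\le B^2$ and $Z'a'_\alpha\le Z^2a_\alpha^2$.

**Proposition 4.1.** *If $a_t,a_x\ge19/20$ on $(L,T)$, then $1-a_t$ and $1-a_x$ are at most $2^{-2^k}$ on $(2^kL,2^kT)$. Moreover $\lambda<\lambda_c$.*

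*Proof.* Suppose that $a_\gamma\ge2/3$. Doubling $u$ gives $1-a'_{\gamma'}\le(1-a_\gamma)^2$, and (2.7) gives $1-a'_\alpha\le3(1-a_\alpha)$. So doubling both sides turns a common bound $\epsilon\le1/20$ into $9\epsilon^2$.

It follows that the gaps to the odd sector, in both directions, are bounded below uniformly in $k$. The free two-point function is dominated by that of a cylinder, so it decays exponentially. By (2.5), $\lambda<\lambda_c$. ∎

Let $\epsilon_0=1/200$. Call $(\lambda,L,T)$ *bad* if $\lambda\le\lambda_c$ and $a_t,a_x\in[\epsilon_0/4,\epsilon_0]$.

**Proposition 4.2.** *There is $R$ such that no bad triple has $L,T\ge R$. No regular sequence of rectangles has both $\lim a_t\le\epsilon_0$ and $\lim a_x\le\epsilon_0$.*

*Proof.* Suppose that a regular sequence $(\lambda_n,L,T)$ has both limits at most $\epsilon_0$. We shall find bad triples with larger sides and strictly smaller $\lambda$.

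If $a_t,a_x\le1/3$, then in the limit
$$Z'\ge A^2+B^2-C^2-D^2\ge Z^2/3.$$
Hence $a'_{\gamma'}\le3a_\gamma$ and $a'_\alpha\le3a_\alpha^2$. So on $(2L,2T)$ both $a_t$ and $a_x$ are at most $27\epsilon_0^2$, and $\varrho\ge1/3$ in both directions. By (4.1), for large $n$,
$$\min(a_t,a_x)<\epsilon_0/2$$
along the whole path formed by the rectangles $(2L,T')$ with $T'\ge2T$ and $(L',2T)$ with $L'\ge2L$. Here we interpolate linearly between integer $L'$. At one end of this path $a_t\to1$, and at the other $a_x\to1$.

At each point of the path, let $\lambda_t$ be the least $\lambda\in[0,\lambda_n]$ with $a_t\le\epsilon_0/2$, or $\lambda_n$ if there is none. Define $\lambda_x$ in the same way. These functions are continuous, their minimum is below $\lambda_n$, and each equals $\lambda_n$ near one end. So they agree somewhere. The common value is positive, since $a_x=1$ when $\lambda=0$. At this point $a_t=a_x=\epsilon_0/2$.

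Rounding $L'$ to an integer changes $a_t$ and $a_x$ by $O(1/L)$. This follows from (2.4), because the share of the lowest level on $(L,2T)$ is at least $a_x(L,2T)$, which only increases as $\lambda$ decreases. So we have the required bad triple.

By (2.6), bad triples with diverging sides form a regular sequence. So there is $R$ such that every bad triple with $L,T\ge R$ yields another with smaller $\lambda$. For fixed $\lambda'<\lambda_c$, the bad triples with $\lambda\le\lambda'$ and $L,T\ge R$ form a compact set, by (2.6) and the simplicity of the lowest level. A triple minimizing $\lambda$ would give a contradiction. Both claims follow. ∎

## 4.2. The time scale

For a regular sequence of rectangles, the sums (2.4) are bounded when divided by the leading term of $A$. So, after rescaling $r$, they converge for all larger $r$ to sums of the same form.

**Lemma 4.3.** *Take a regular sequence of rectangles at $\lambda_c$, and multiply $r$ by $M\ge1$. For fixed $M$, the limit of $a_\alpha$ is positive. As $M\to\infty$, we have $a_\gamma\to1$ and $a_\alpha\to0$. This remains true if $M$ diverges with $n$.*

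*Proof.* The first claim follows from Theorem 3.3 when $M$ is a power of two, and then from (4.1) in general.

As $M\to\infty$, the normalized limiting sums decrease to integers $A_\infty\ge1$, $B_\infty$, $C_\infty$, $D_\infty$. By (3.4), doubling multiplies the positive bounded quantity $A-C$ by $A+C$. Hence $A_\infty=1$ and $C_\infty=0$. The values $(1,0)$, $(0,1)$ and $(1,1)$ of $(B_\infty,D_\infty)$ are excluded by Proposition 4.2, Proposition 4.1 and (2.3), respectively. The last claim holds because the normalized sums decrease in $r$ for each $n$. ∎

**Proposition 4.4.** *There is a function $T(L)$, with $L^\kappa\le T(L)\le L^K$ for large $L$, such that the following holds. Every sequence of rectangles with sides comparable to $L_n$ and $T(L_n)$ is regular. If $\lambda_n=\lambda_c$, then $P_0/Z\to0$ along it.*

*Proof.* By monotonicity we may work at $\lambda_c$. For each large $L$ there is $T(L)\ge R$ with $a_t,a_x\ge\epsilon_0/2$. Otherwise the argument with $\lambda_t,\lambda_x$, along the path $\{(L,T):T\ge R\}$, would produce a bad triple. We have $T(L)\to\infty$, since a line without deaths is a winding cycle.

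For two regular sequences $(L_1,T_1)$ and $(L_2,T_2)$, we claim that $L_2/L_1\to\infty$ if and only if $T_2/T_1\to\infty$. Suppose that the first ratio diverges and the second is bounded. Let $T_3=2^jT_1$ with $j$ large. Lemma 4.3 applied to $(L_2,T_2)$ shows that $a_t(L_2,T_3)$ is near $1$. The same lemma applied to $(L_1,T_3)$ shows that it tends to $0$. The converse is symmetric.

Consequently $T(L')\le KT(L)$ when $L'\le2L$, and $T(L')\le T(L)/2$ when $L'\le L/K$. This gives the power bounds.

Given a sequence $(L,T)$ as in the statement, choose a regular sequence $(L_1,T_1)$ whose sides are smaller by large bounded factors. By Lemma 4.3, $(L,T_1)$ is regular, and so $a_x(L,T)$ has a positive limit. The same holds for $a_t$ by symmetry.

It remains to show that $B=D$ in the limit. Take $v$ horizontal, and write $E_A,\dots,E_D$ for the lowest rescaled levels. Doubling $T$ multiplies $B-D$ by $B+D$. If $E_B=E_D$, the bounded quantity $e^{TE_B}(B-D)$ is multiplied by at least $2$, so it vanishes.

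Suppose instead that $|E_B-E_D|=\epsilon>0$. By (3.4) with $u$ and $v$ exchanged, the sums for the ring of length $2L$ are
$$\tilde B=AB+CD,\qquad\tilde D=AD+BC.\tag{4.2}$$
By (2.3), their lowest levels are $E_A+E_B$ and $E_A+E_D$. So the difference $\epsilon$ persists on all rings $2^jL$. Thus either $B/Z$ or $D/Z$ tends to $0$ as $j\to\infty$ on the rectangles $(2^jL,2T(2^jL))$.

These rectangles are uniformly regular, which excludes $D/Z\to0$. If $B/Z\to0$, a diagonal subsequence is regular and has $B=0$ in the limit. By (4.2) and $C\le B$, the same then holds after any number of doublings of $L$. This contradicts Lemma 4.3. ∎

# 5. The massive scaling limit

> *Summary.* On the disordered side of the critical point, the doubling identities are shown to force the free-fermion solution.

Let $\lambda_n<\lambda_c$, $\lambda_n\to\lambda_c$ and $L_n\to\infty$. Measure space in units of $L_n$ and time in units of $T(L_n)$, and rescale areas, $f$ and $\tau$ accordingly. A sequence of rectangles is *macroscopic* if its sides have positive finite limits. We assume the following.

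- **(M1)** Some macroscopic rectangle has $a_t,a_x\ge19/20$ for all $n$.
- **(M2)** Some macroscopic rectangle has $\lim\min(a_t,a_x)<1$.

A *dyadic lattice* is a sublattice of a macroscopic rectangle, given by a fixed integer matrix whose determinant is a power of two. Dyadic lattices are regular. In this chapter $Z$, $P_g$, $f$ and so on denote limits, so that (3.4) holds exactly, and (2.8) holds with $\mathcal E_1=\mathcal E_2=0$.

**Theorem 5.1.** *There are $m_x,m_t>0$ such that, with $\nu=m_t/m_x$, every macroscopic rectangle $(L,T)$ satisfies*
$$\frac{P_t}{P_d}=\prod_{p\in\frac{2\pi}L(\mathbb Z+\frac12)}\tanh\frac{T\sqrt{m_t^2+\nu^2p^2}}2,\qquad-\frac{P_0}{P_x}=\prod_{p\in\frac{2\pi}L\mathbb Z}\tanh\frac{T\sqrt{m_t^2+\nu^2p^2}}2 .$$
*The same formulae hold with space and time exchanged and $\nu$ replaced by $1/\nu$.*

## 5.1. A measure on towers

By Proposition 4.1 and $Z'\ge a_\gamma Z^2$, the $2^k$-fold dilate of the rectangle in (M1) has $\log Z\le K2^{-2^k}$. By (2.4), $\log Z/|\Lambda|$ decreases in each side of a rectangle, and a twist can only decrease it. Small rectangles are reached by finitely many regular doublings. So, for axial bases with $\ell,r\ge\delta$, and for $|w|\ge\delta$,
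$$0\le\log Z\le K\ell r\,e^{-\kappa\min(\ell,r)},\qquad f(w)\le Ke^{-\kappa|w|}.\tag{5.1}$$
Here $K$ depends on $\delta$. These bounds hold before the limit, uniformly in $n$.

**Lemma 5.2.** *Every dyadic lattice has $P_0<0$. For an axial basis with $\ell$ large, continue $P_0$ to complex $r$ by (2.4), keeping the twist fixed. Then*
$$\big|\log|P_0|\big|\le1+K\ell e^{-\kappa\operatorname{Re}r}\qquad(\delta\le\operatorname{Re}r\le\ell).$$

*Proof.* The leading term of $A$ is at least $1$. So (5.1) shows that large rectangles of bounded shape have $Z\to1$ and $a_t,a_x\to1$. Thus $B\to0$, $D\to1$ and $P_0\to-1$. By (3.4) the sign of $P_0$ is unchanged on passing to a sublattice of index two, and this proves the first claim.

Comparing the lengths $r$ and $2r$ shows that a single term carries almost all of $D$. So $|P_0|\ge\frac12$ for any twist when $\ell\le\operatorname{Re}r\le2\ell$. For smaller $r$, double $u$ until this range is reached. The identity $P_0'=P_0P_v$ extends analytically in $r$. Both $|P_v|$ and $|P_0|$ are at most the untwisted $Z$ at $\operatorname{Re}r$. Summing (5.1) gives the bound. ∎

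For each nonzero class, define $X$ by
$$e^{-4X_v}=\frac{|P_0|P_v}{P_uP_{u+v}}=\frac{D^2-B^2}{A^2-C^2}.$$
By (2.3), $X_v\ge0$. Put $Y=X_u+X_{u+v}$. Then
$$\tanh Y=B/D,\qquad\tanh(X_u-X_{u+v})=C/A,$$
and (3.4) gives
$$X'_v+X'_{v+2u}=2X_v.\tag{5.2}$$

Fix $\Lambda_0$. A step of a tower has the form $\Lambda_{j+1}=\langle g,2\Lambda_j\rangle$, for a class $g$ of $\Lambda_j$. Give mass $X_g(\Lambda_j)/|\Lambda_j|$ to the set of towers which take this step. By (5.2), this defines a finite positive measure on towers. We shall compute its atoms, and then show that irrational towers carry no mass.

## 5.2. The atoms

**Lemma 5.3.** *For every dyadic lattice,*
$$\log Z(\Lambda)\le K+|\Lambda|\sup\{f(w):w\in\Lambda\text{ primitive}\},$$
*where $K$ depends only on $W$.*

*Proof.* Since $P_0<0$, we have $\sum_\beta a_\beta>1$. If some $a_\beta$ is below $\epsilon_1^2/9$, then another is below $\epsilon_1/3$ by (2.1), and the lattice is thin.

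Descend through $\Lambda,2\Lambda,4\Lambda,\dots$ in steps of index two, until a thin lattice is reached. Before that, $Z'\ge\epsilon_1^2Z^2/9$, so $\log Z$ per unit area drops by at most $K/|\Lambda|$ in total. If no thin lattice is reached, use (5.1). Otherwise apply Corollary 2.5 for each $n$, together with (2.9). If the vectors $w_n$ supplied by the corollary diverge, then $f(w_n)\to0$ by (5.1). ∎

Vectors of $\langle v,u\rangle$ outside $\mathbb Zv$ have length at least $|\Lambda|/|v|$. Hence, uniformly for $v$ in a compact set not containing $0$, and for large $|\Lambda|$,
$$\log Z(\langle v,u\rangle)=|\Lambda|f(v)+O(1).\tag{5.3}$$

**Lemma 5.4.** *Put $d(v)=\sum_{i\ge0}2^if(2^iv)$ and $h=\frac12(f+d)$.*

*(a) The tower ending at $v$ has mass $h(v)$. Along it, $|\Lambda|^{-1}\log D\to-d(v)$.*

*(b) Off the axes, $f(v)$ depends only on the limit of $v$, and is continuous.*

*(c) $f(0,t)=\limsup_{x\to0}f(x,t)$, and likewise on the other axis.*

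*(d) There is a closed disc $U$, off the axes, on which $f(v)-f(2v)\ge\kappa$.*

*Proof.* (a) Let $\Lambda_j=\langle v,2^ju\rangle$. By (3.4), $\log|P_0|/|\Lambda_j|$ increases by $Y/|\Lambda_j|$ at each step. It is bounded above, so it has a limit $-\tilde d(v)$, and $Y=o(|\Lambda_j|)$. Hence $\log P_v$ and $\log D$ have the same rate as $\log|P_0|$. Since $|X_u-X_{u+v}|\le Y$, both $\log P_u$ and $\log P_{u+v}$ have the same rate as $\log Z$, which is $f(v)$ by (5.3). So the mass is $\frac12(f+\tilde d)$.

The identity $P_0(\langle2v,u\rangle)=P_0P_u$ gives $\tilde d(v)=f(v)+2\tilde d(2v)$. By Lemma 5.2, $2^i\tilde d(2^iv)\to0$. Thus $\tilde d=d$.

(b) Compute $d(x,t)$ along the tower $\langle(x,t),(0,2^jt)\rangle$. This has an axial basis with $r=|x|$. By Lemma 5.2, $|xt|\,d(x,t)$ is a limit of locally bounded harmonic functions of complex $r$. So $d$ depends only on the limit of $x$ and is Lipschitz in it, locally uniformly in $t$. The tower $\langle(x,t),(2^jx,0)\rangle$ gives the same for $t$. Finally, $f(v)=d(v)-2d(2v)$.

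(c) By (2.4), $f(x,t)\le f(0,t)$. Fix $\epsilon>0$ and a large rectangle $(L,t)$. Finitely many levels carry almost all of $Z$. By the pigeonhole principle there is a twist $x\in(0,\epsilon)$, a dyadic multiple of $L$, for which all their phases are nearly trivial. Then (2.9) and Lemma 5.3 give
$$Lt\,f(0,t)\le1+\log Z(\langle(L,0),(x,t)\rangle)\le K+Lt\max\{f(x,t),Ke^{-\kappa L}\}.$$
Let $L\to\infty$.

(d) By (b), (c) and (5.1), it suffices to show that $f$ does not vanish on both axes. By (M2) we may suppose that $a_t<1$ on a rectangle $(L,T)$. Then $X_t+X_d>0$. Doubling $L$ replaces this sum by $2X_t$, which is no smaller, since $C\ge0$.

Suppose that $h(0,T)=0$. With $v=(0,T)$, part (a) shows that $A$ and $D$ have the same lowest level. As $L\to\infty$ we have $a_x\to1$, by Lemma 4.3 and monotonicity. So $a_t\to1$ as well, and every $X$ tends to $0$. This is a contradiction. ∎

## 5.3. Irrational towers

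We shall use the following estimate twice. Suppose that $|C|\le\epsilon^2A$ and $|C'|\le\epsilon^2A'$, where $\epsilon\le\frac14$. Since $A|C|\le D^2$, we have $|C|\le\epsilon D$. Similarly $|C'|\le\epsilon D'\le\epsilon(D^2+\Delta_A)$. As $\Delta_A=C^2-C'$, it follows that $\Delta_A\le2\epsilon D^2$. So
$$|B'-B^2|=|D'-D^2|\le2\epsilon D^2.\tag{5.4}$$

**Lemma 5.5.** *For each sequence $v$ with limit in $U$ there is $\delta(v)\in[\kappa,\infty]$ such that*
$$Y\asymp e^{-\delta(v)|\Lambda|}$$
*for all dyadic lattices $\Lambda=\langle v,u\rangle$ with $|\Lambda|\ge K$. The constants are uniform in $v$ and $u$.*

*Proof.* By Lemma 2.2 and (5.3),
$$a_\alpha\le Z(\langle2v,u\rangle)/Z(\Lambda)^2\le Ke^{-\kappa|\Lambda|},$$
and the same holds for $a_{\alpha+\gamma}$. So $\Lambda$ is thin. For large $n$, the tower of Corollary 2.5 must end at $v$, since otherwise $Z$ would be too small. Thus $B/Z\asymp e^{-|\Lambda|\tau(v)}$.

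On thin lattices $|C|/A\le(D/A)^2$ is small, so (5.4) gives $D'\asymp D^2$. Also $Z'\asymp Z^2$. Lemma 5.4(a) therefore gives $D/Z\asymp e^{-2|\Lambda|h(v)}$. Hence $B/D\asymp e^{-\delta(v)|\Lambda|}$, where $\delta=\tau-2h$.

Let $\rho=B/D<1$ along the tower. By (3.4) and (5.4),
$$1-\rho'=(1-\rho^2)(1+o(1)).$$
So $\rho\to0$, and $\delta(v)>0$. Every sequence $v$ in $U$ is primitive in the rectangle that it spans. We may therefore apply this to a sequence which nearly minimizes $\tau-2h$ for each $n$. This gives the uniform lower bound on $\delta$. ∎

Call a dyadic lattice *divisible* if its unscaled horizontal coordinates are divisible by a diverging power of two. Its vectors may then be halved any fixed number of times.

**Proposition 5.6.** *For a divisible $\Lambda_0$, the irrational towers have total mass zero.*

*Proof.* Call a lattice *round* if its second minimum is at most twice its systole. An irrational tower contains infinitely many round lattices. Otherwise, at each late step the shortest vector is either kept or doubled. It is eventually doubled, and after that the condition $\Lambda_{j+1}\ne2\Lambda_{j-1}$ forces a doubling at every step. This contradicts Minkowski's theorem.

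Let $\Lambda_j$ be round, and let $g$ be a nonzero class. Round lattices form a compact family up to scale. So, for some $2^i\asymp|\Lambda_j|^{1/2}$, the disc $2^iU$ contains a primitive vector $w\in\Lambda_j$ outside the class $g$. Write $\Lambda_j=\langle w,u\rangle$. By (5.2),
$$2Y(\langle v,u\rangle)=Y(\langle2v,u\rangle)+Y(\langle2v,u+v\rangle).\tag{5.5}$$
Hence, by Lemma 5.5,
$$X_g(\Lambda_j)\le Y(\langle w,u\rangle)\le2^iY(\langle2^{-i}w,u\rangle)\le K\exp(-\kappa2^{j/2}).$$
There are at most $3\cdot2^j$ possible steps at depth $j$. The Borel–Cantelli lemma completes the proof. ∎

Define $k$ by Möbius inversion from $h(v)=\sum_{j\ge1\text{ odd}}k(jv)$. It is continuous off the axes. Outside any neighbourhood of $0$, it is bounded and decays exponentially. We have shown that, for every divisible lattice,
$$X_g(\Lambda)=\frac{|\Lambda|}2\sum_{v\in g}k(v).\tag{5.6}$$

## 5.4. Proof of Theorem 5.1

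Fix a divisible $v\in U$, of slope $s$. Let $u=(0,y)$, where $y>0$ is a multiple of the height of $v$ by a power of two divided by an odd integer. Such $y$ are dense in $(0,\infty)$, and the lattices $\langle2^{-i}v,u\rangle$ are dyadic.

As $i\to\infty$, the sums in (5.6) become Riemann sums. We obtain
$$X_u-X_{u+2^{-i}v}\to0,\qquad Y\to y\sum_{j\ge1\text{ odd}}\mathcal R(jy),\qquad\text{where }\ \mathcal R(y)=\int k(x,sx+y)\,dx.$$
Let $\rho(y)$ be the limit of $B/D=\tanh Y$. The first limit says that $C/A\to0$, both for $y$ and for $2y$. So (5.4) gives the exact relation
$$\rho(2y)=\rho(y)^2.$$

By (5.5), $Y(\langle2^{-i}v,u\rangle)$ is the average over $j$ of $Y(\langle v,u+j2^{-i}v\rangle)$. So Lemma 5.5 gives $\rho(y)\asymp e^{-m(s)y}$ for large $y$, for some $m(s)\in(0,\infty]$. Combining the two facts, $\rho(y)=e^{-m(s)y}$. Since $\operatorname{artanh}\rho=\sum_{j\text{ odd}}\rho^j/j$, continuity and Möbius inversion give
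$$\int k(x,sx+y)\,dx=\frac{e^{-m(s)y}}y\qquad(y>0).\tag{5.7}$$
This holds for all $s$ in an interval.

Since $h\ge0$, it follows that $\iint(t-sx)^2h\,dx\,dt$ is a fixed multiple of $m(s)^{-2}$. In particular, $|v|^2h(v)$ is integrable. The function $h$ is positive on $U$ and invariant under reflection in the axes. Therefore
$$m(s)^{-2}=m_t^{-2}+s^2m_x^{-2}$$
for some $m_x,m_t\in(0,\infty)$. Let $\mathrm K_1$ be the modified Bessel function, and put
$$k_0(x,t)=\frac{m_xm_t}\pi\,\frac{\mathrm K_1(z)}z,\qquad z=\sqrt{m_x^2x^2+m_t^2t^2}.$$
The standard identity
$$\int k_0(x,t)e^{ipx}\,dx=\frac1t\,e^{-t\sqrt{m_t^2+\nu^2p^2}}\qquad(t>0),\tag{5.8}$$
taken at $p=0$ and rotated, shows that $k_0$ also satisfies (5.7).

Let $h_0(v)=\sum_{j\ge1\text{ odd}}k_0(jv)$. Then $h-h_0$ integrates to zero against $(t-sx)^j$, for all $j\ge2$ and all $s$ in an interval. So all moments of $|v|^2(h-h_0)$ vanish. This function has exponential tails, so it is zero almost everywhere. By Lemma 5.4(b), $k=k_0$ off the axes.

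The function $f$ is recovered from $h$ through $d(v)=\sum_ih(2^iv)$ and $f=2h-d$. So off the axes it agrees with a function which is continuous across them. By Lemma 5.4(c), $k=k_0$ on the axes as well.

Now apply Poisson summation to (5.6), using (5.8). We get
$$X_t\pm X_d=\sum_p\operatorname{artanh}e^{-T\sqrt{m_t^2+\nu^2p^2}},$$
where $p$ runs over $\frac{2\pi}L\mathbb Z$ for the upper sign, and over $\frac{2\pi}L(\mathbb Z+\frac12)$ for the lower sign. These are the stated formulae for divisible rectangles. By (2.4) with $v$ vertical, the limiting weights of a rectangle depend only on the limit of $L$. So the formulae hold for all macroscopic rectangles. ∎

# 6. Consequences and extensions

> *Summary.* We recover the spectrum from the ratios of Theorem 5.1, and pass to the critical point by letting the mass tend to zero.

## 6.1. Proof of Theorem 1.2

Take $v$ horizontal, and divide all sums by the leading term of $A$. Suppose that $P_t/P_d=\prod_p\tanh(T\epsilon_p/2)$ for all $T$, with every $\epsilon_p>0$. By (3.4), $P_t(2T)=P_t(T)P_d(T)$. So
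$$F(T)=P_d(T)\Big/\prod_p(1+e^{-T\epsilon_p})$$
satisfies $F(2T)=F(T)^2$. It has a positive finite limit as $T\to\infty$, so $F=1$. Thus
$$A\pm C=\prod_p(1\pm e^{-T\epsilon_p}).\tag{6.1}$$

Now let $\lambda_n\uparrow\lambda_c$. Let $L_n$ be the least power of two for which $a_t,a_x\ge19/20$ on $(L_n,T(L_n))$. It exists by (2.6), and it diverges by Proposition 4.1. This rectangle satisfies (M1), and the one for $L_n/2$ satisfies (M2).

Theorem 5.1 and (6.1) give the claimed limit along the ultrafilter, with $\xi=L_n/m_x$ and $m=m_t/T(L_n)$, locally uniformly in $(\ell,t)$. For each $\lambda$, choose $(\xi,m)$ to nearly minimize the distance to this limit, in a metric for locally uniform convergence. The distance then tends to $0$ along every ultrafilter, and the theorem follows. ∎

## 6.2. Proof of Theorem 1.1

Let $L_n\to\infty$, and use the units of Chapter 5. Fix a large integer $M$. By Proposition 4.1 and (2.6), we can choose $\lambda_n<\lambda_c$, with $\lambda_n\to\lambda_c$, so that $\min(a_t,a_x)=19/20$ on the square $(M,M)$. Theorem 5.1 applies, with masses depending on $M$.

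*The masses vanish as $M\to\infty$.* By monotonicity and Proposition 4.4, the unit square has
$$P_x/P_d\ge a_x\ge\kappa,\qquad P_t/P_d\ge a_t\ge\kappa,\tag{6.2}$$
uniformly in $M$. Suppose that both masses stay bounded below. Then $X_d$ is bounded on the unit square by (5.6), and so are $X_x$ and $X_t$ by (6.2). For nonzero integer vectors $v$ we have $k_0(Mv)\le e^{-\kappa(M-1)}k_0(v)$. So every $X$ tends to $0$ on $(M,M)$, contrary to the choice of $\lambda_n$.

Thus one mass, say $m_x$, tends to $0$ along a subsequence. The product formula for $P_x/P_d$ and (6.2) show that $m_t/m_x$ is bounded. So $m_t\to0$, and by symmetry $m_x/m_t$ is bounded. We may therefore assume that $m_t/m_x\to\nu\in(0,\infty)$.

*Passage to the critical point.* Put $q=e^{-2\pi\nu T/L}$. As $M\to\infty$, Theorem 5.1 gives
$$\frac{P_0}{P_d}\to0,\qquad\frac{P_t}{P_d}\to\prod_{n\ge1}\frac{(1-q^{n-1/2})^2}{(1+q^{n-1/2})^2},\qquad\frac{P_x}{P_d}\to2q^{1/8}\prod_{n\ge1}\frac{(1+q^n)^2}{(1+q^{n-1/2})^2}.\tag{6.3}$$
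For the last limit we used Jacobi's transformation $(\vartheta_4/\vartheta_3)(i/y)=(\vartheta_2/\vartheta_3)(iy)$.

These ratios determine the limits $\bar a_\beta$ of the three numbers $a_\beta$, and $\sum\bar a_\beta=1$. Let $a^c_\beta$ be the limits at $\lambda_c$ for the same rectangle. Monotonicity gives $a^c_\beta\le\bar a_\beta$. Proposition 4.4 gives $\sum a^c_\beta=1$. So $a^c_\beta=\bar a_\beta$, and the limits in (6.3) are the values at $\lambda_c$.

By (6.1), at $\lambda_c$,
$$A\pm C=\prod_{n\ge1}(1\pm q^{n-1/2})^2,\qquad B=D=q^{1/8}\prod_{n\ge1}(1+q^n)^2.\tag{6.4}$$
This holds for all $T$, so the rescaled levels converge with their multiplicities. The first excited level identifies $\nu$ as the limit of $\nu_LT(L_n)/L_n$, for every ring whose length $L$ is comparable to $L_n$. This proves (i) and (ii).

For (iii), return to lattice units. By (4.2) and (6.4), the lowest odd level of the doubled ring satisfies
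$$E_1(2L)=E_0(L)+E_1(L)+o(\nu_L/L).$$
With (ii), this gives $E_0(2L)-2E_0(L)=(1+o(1))\pi\nu_L/8L$. Summing over doublings, and using (ii) again,
$$\frac{E_0(L)}L-e_\infty=-(1+o(1))\frac{\pi\nu_L}{16L^2}\sum_{j\ge0}4^{-j}=-(1+o(1))\frac{\pi\nu_L}{12L^2}.\qquad∎$$

## 6.3. Further questions

Formula (6.4) also gives the spectrum with antiperiodic spins, namely $C+D$. Three matters are left open.

1. We have shown that $\nu_L$ varies slowly, but not that it converges.
2. The dimensions $\frac18$ and $1$ appear here as energy levels. We have not derived the corresponding power laws for correlations on the infinite ladder.
3. Lemma 2.2 needs only ferromagnetic pair interactions, but the later chapters use reflection positivity in space. Removing this would extend the results to all finite-range ferromagnetic chains.
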